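# Generalized correlation lengths of the random Ising chain in a transverse field: One equation for the whole hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the lengths $\xi_q$ that govern the decay of the $q$-th moment of the spin correlation function, for the McCoy–Wu model on a cylinder of circumference $L_\tau$ and for the random transverse-field Ising chain at inverse temperature $L_\tau$. We prove that they obey one explicit equation, up to a bounded factor in $L_\tau$. It holds for moments of both signs, at any disorder strength, and uniformly across the critical point. It gives $\nu_q=2$ for $q>0$, $\nu_0=1$, and $z_q=\infty$ for $q\ge0$, while each negative moment has its own critical temperature. Away from criticality we find a continuous family of finite-size correction exponents. We also obtain the universal large-deviation function of the correlations.

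---

Near the critical point of a random quantum chain the correlations are so broadly distributed that no single length describes them. The simplest example is the Ising chain in a transverse field, whose classical counterpart is the layered model of McCoy and Wu [1]. Shankar and Murthy [2] obtained its typical correlation length. Fisher's renormalization group [3] predicts the exponents $\nu=1$ for typical and $\nu=2$ for averaged correlations, and lengths that grow only logarithmically with the inverse temperature. These predictions have been tested numerically [4], extended to end-to-end correlations [5], and related to random walks [6].

Crisanti and Rieger [7] studied the hierarchy of lengths $\xi_q$ attached to the moments of the correlation function [8]. Using cylinders with $L_\tau\le8$ they fitted $\xi_q\sim L_\tau^{1/z_q}$ with $z_0,z_1,z_2$ between $1.7$ and $5.3$, and found $\nu_0\simeq0.7$ and $\nu_1\simeq1$. They suggested that $\nu=2$ belongs to the limit $q\to\infty$, and left open whether all $\xi_q$ diverge at the same temperature. The closest rigorous results concern a different quantity, the Lyapunov exponent of the random-field Ising chain, whose Derrida–Hilhorst singularity [9] has been analyzed both off criticality [10] and at criticality [11]. Fluctuations of related matrix products have been studied in solvable cases [12]. We know of no determination of the bulk $\xi_q$ for general $q$.

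In this paper we solve that problem without renormalization or a weak-disorder limit. For $q=0$ and $q=1$ the critical behavior that we find is Fisher's. What is new is the result for arbitrary real $q$, with a rigorous error bound that is uniform in $q$ and in the temperature.

We consider the Hamiltonian
$$
\mathcal H=-\sum_{i,j}\tilde J_i\,S_{i-1,j}S_{i,j}-\sum_{i,j}\tilde K_i\,S_{i,j}S_{i,j+1},\tag{1}
$$
where $i\in\mathbb Z$ labels the columns and $j$ has period $N=L_\tau$. The pairs $(\tilde J_i,\tilde K_i)$ are independent and identically distributed in a compact subset of $(0,\infty)^2$. This includes the binary distribution of [7]. With $J_i=\tilde J_i/T$ and $K_i=\tilde K_i/T$ we put
$$
X_i=\ln\coth J_i-2K_i,\qquad \phi(s)=\ln\,[e^{-sX}]_{\rm av},\qquad v=[X]_{\rm av},\qquad \sigma^2={\rm Var}\,X .\tag{2}
$$
Each $X_i$ has a positive derivative in $T$, and $T_c$ is fixed by $v=0$. We assume $\sigma>0$ at $T_c$, so that $\delta=v/\sigma^2$ is proportional to $T-T_c$ near $T_c$.

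We work in the Griffiths region, the open interval around $T_c$ in which $X$ takes both signs. There $\phi$ has a unique minimum $s_*$, which has the sign of $\delta$. We restrict $T$ to a compact subinterval and $q$ to a bounded set. Then $|X|\le D$ for some $D$, $s_*$ is bounded, and $\phi''\ge c$ on bounded sets. Here and below, $c$ and $C$ are positive constants independent of $N$, $T$, $q$ and the distance $r$.

For $G(r)=\langle S_{0,j}S_{r,j'}\rangle$ the generalized correlation lengths are
$$
\xi_q^{-1}=-\lim_{r\to\infty}\frac{\ln\,[G(r)^q]_{\rm av}}{qr},\qquad \xi_0^{-1}=-\lim_{r\to\infty}\frac{[\ln G(r)]_{\rm av}}{r}.\tag{3}
$$
As in [7], $r\to\infty$ is taken at fixed $N$. The limits exist and do not depend on $j,j'$, as we show below.

To state the result, let $s_\pm(\lambda)$ be the roots of
$$
\phi(s_\pm)=-\lambda .\tag{4}
$$
For $\lambda\le\lambda_*=-\phi(s_*)$ they are real, with $s_-\le s_+$. By Rouché's theorem they continue, for $\lambda_*<\lambda\le\lambda_*+c$, to a conjugate pair within distance $\frac12$ of $s_*$:
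$$
s_\pm=s_*\pm ik+O(k^2),\qquad \lambda-\lambda_*=\tfrac12\phi''(s_*)k^2+O(k^4),\qquad k={\rm Im}\,s_+ .\tag{5}
$$
For $q\neq0$ we define
$$
\lambda_\infty=\begin{cases}-\min_{0\le s\le q}\phi(s),&q>0,\\ -\max\{0,\phi(q)\},&q<0,\end{cases}\qquad\quad \Delta=s_+(\lambda_\infty)-s_-(\lambda_\infty).\tag{6}
$$
Call $\lambda\le\lambda_*+c$ *admissible* if $(\lambda-\lambda_\infty)/q>0$. Then $p(u)=(u-s_-)(u-s_+)$ has the sign of $q$ on the closed interval between $0$ and $q$. The function
$$
\ell(\lambda)=\int_0^q\frac{du}{(u-s_-)(u-s_+)}\tag{7}
$$
is therefore positive and continuous, and it diverges as $\lambda\to\lambda_\infty$.

**Theorem 1.** *Fix $d_0<1$. There is a constant $C$ such that, whenever $q\ne0$, $\Delta\le2d_0$ and $N\ge C$, the number $q/\xi_q$ is admissible and*
$$
\bigl|\,\ell(q/\xi_q)-\ln N\,\bigr|\le C .\tag{8}
$$

Near $T_c$ the condition on $\Delta$ holds for all $q>0$ and for a fixed range of negative $q$. The next theorem does not need it.

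**Theorem 2.** *Fix $q\neq0$ and $T$ in the Griffiths region. Then $q/\xi_q\to\lambda_\infty$ as $N\to\infty$.*

*(a) If $q>0$ and $0\le s_*\le q$, then*
$$
\frac q{\xi_q}=-\phi(s_*)+\frac{\pi^2\phi''(s_*)}{2\,(\gamma\ln N+O(1))^2},\tag{9}
$$
*where $\gamma=1$ for $0<s_*<q$ and $\gamma=2$ for $s_*\in\{0,q\}$.*

*(b) In all other cases with $\phi(q)\neq0$ or $q>0$,*
$$
\xi_q^{-1}-\lambda_\infty/q=N^{-\Delta+o(1)} .\tag{10}
$$
*For $\Delta<2$ the left side lies between two positive multiples of $N^{-\Delta}$.*

*(c) If $q<0$, $\phi(q)=0$ and $\Delta<2$, then $\xi_q$ lies between two positive multiples of $N^{\Delta/2}$.*

We begin the proofs by removing the dependence on the rest of the cylinder. Call a column frozen if its spins are constrained to be equal. Let $g_{0,r}=g_r$ be the correlation of columns $0$ and $r$ when both are frozen. It involves only the couplings between them.

By Griffiths' inequality, freezing increases correlations. In the random-cluster representation [13], each edge of column $i$ is open with conditional probability at least $\tanh K_i$, and conditioning all of them to be open freezes the column. Hence
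$$
e^{-CN}g_r\le G(r)\le g_r,\qquad e^{-CN}g_{0,r}\,g_{r,r+r'}\le g_{0,r+r'}\le g_{0,r}\,g_{r,r+r'} .\tag{11}
$$
The two factors are independent. Fekete's lemma now gives the limits (3), together with
$$
\bigl|\,q^{-1}\ln[G(r)^q]_{\rm av}+r/\xi_q\,\bigr|\le CN\tag{12}
$$
and the same bound for $q=0$. In particular $\xi_q^{-1}$ is continuous in $q$. By Jensen's inequality it is nonincreasing.

Next we compare $g_r$ with a functional of the random walk $V_j=\sum_{l<j}X_l$. Consider the numbers
$$
\exp\sum_{n=1}^k\,(V_{j_n}-V_{i_n}-\Gamma),\qquad k\ge0,\quad 1\le i_1\le j_1<i_2\le j_2<\dots<i_k\le j_k\le r .\tag{13}
$$
Let $Z_\infty(\Gamma)$ be their maximum and $Z_2(\Gamma)$ the square root of the sum of their squares. Thus $\ln Z_\infty$ is the upward truncated variation of the walk [14], and $Z_2^2$ is a random-field Ising partition function.

**Lemma 1.** *In every sample, $Z_\infty(\ln N+C)\le 1/g_r\le Z_2(\ln N-C)$.*

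*Proof.* Use the bond variables $\tau_i=S_{i-1}S_i$ and set $\tanh K_i^*=e^{-2K_i}$. Up to a scalar, the transfer matrix in the time direction is $\mathcal T=e^{H_J/2}e^{H_K}e^{H_J/2}$, with
$$
H_J=\sum_{i=1}^rJ_i\tau_i^z,\qquad H_K=\sum_{i=1}^{r-1}K_i^*\tau_i^x\tau_{i+1}^x .
$$
We have $g_r={\rm Tr}(P\mathcal T^N)/{\rm Tr}\,\mathcal T^N$, where $P=\prod_i\tau_i^z$.

After the Jordan–Wigner transformation [15], conjugation by $\mathcal T$ acts on the $2r$ Majorana operators as $UU^\dagger$, where $U=e^{\mathsf J}e^{\mathsf K}$. Up to signs, $\mathsf J$ has blocks $J_i\sigma^y$ on the index pairs $(2i-1,2i)$, and $\mathsf K$ has blocks $K_i^*\sigma^y$ on the pairs $(2i,2i+1)$. Let $e^{\pm2\varepsilon_n}$ be the eigenvalues of $UU^\dagger$. Since $P$ is the fermion parity up to a sign, and $g_r\ge0$,
$$
g_r=\prod_{n=1}^r\tanh(N\varepsilon_n).\tag{14}
$$

The matrix
$$
Y=\tfrac12\bigl(U-(U^\dagger)^{-1}\bigr)=\sinh\mathsf J\cosh\mathsf K+\cosh\mathsf J\sinh\mathsf K
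$$
has the singular values $\omega_n=\sinh\varepsilon_n$, each twice. It connects only even with odd indices. Both of its blocks are triangular with nonzero diagonal, so $\varepsilon_n>0$. The matrix ${\rm diag}((-1)^n)$ conjugates $UU^\dagger$ into its inverse and so exchanges the eigenspaces for $\pm\varepsilon_n$. Each block therefore has each $\omega_n$ once.

Up to phases, the block with even rows is the upper bidiagonal matrix $B$ with
$$
B_{ii}=\sinh J_i\cosh K^*_{i-1},\qquad B_{i,i+1}=\cosh J_i\sinh K_i^*,\qquad K_0^*=0 .
$$
Its inverse is
$$
(B^{-1})_{ij}=(-1)^{j-i}\,\frac{e^{V_j-V_i}}{\cosh K^*_{i-1}\,\sinh J_j}\;\mathbf 1_{i\le j}.\tag{15}
$$
A minor of the matrix $(\mathbf 1_{i\le j})$ equals $1$ if its row and column indices interlace as in (13), and $0$ otherwise. The nonzero $k\times k$ minors of $B^{-1}$ thus have modulus $\exp\sum_n(V_{j_n}-V_{i_n}+O(1))$.

Now $c\,\omega_n\le\varepsilon_n\le\omega_n$, and $\max(1,1/x)\le\coth x\le(1+x^{-2})^{1/2}$. Hence
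$$
\max_k\,N^{-k}\,\|{\wedge^k}B^{-1}\|\le\frac1{g_r}\le\det\bigl(1+CN^{-2}(B^{\rm T}B)^{-1}\bigr)^{1/2}.
$$
On the left, the norm of the matrix of minors is at least its largest entry. On the right, we expand in squared minors by the Cauchy–Binet formula. ∎

The same steps apply to the quantum chain $-\sum J_i\sigma^z_{i-1}\sigma^z_i-\sum h_i\sigma_i^x$ at inverse temperature $N$, with couplings bounded away from $0$ and $\infty$. With $n$ Trotter slices one has $(\tanh K_i)^n=e^{-2Nh_i}$, so (11) survives the limit $n\to\infty$. Equation (14) holds with $\varepsilon_n=\omega_n$, $B_{ii}=J_i$ and $B_{i,i+1}=h_i$. All our results therefore hold for this chain, with $X_i=\ln(h_i/J_i)$ and with a common factor of the fields in place of $T$.

Both functionals obey a simple recursion. Let $a\oplus b$ denote $\max(a,b)$ for $Z_\infty$ and $\frac12\ln(e^{2a}+e^{2b})$ for $Z_2$. Start from $(a,b)=(-\infty,0)$ and make three moves at each site $n$:
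$$
a\to a\oplus b,\qquad b\to b\oplus(a-\Gamma),\qquad a\to a+X_n .\tag{16}
$$
These open an interval of (13), close one, and advance the walk. After $r$ rounds, $b=\ln Z$. The moves are monotone and commute with a common shift of $a$ and $b$. A finite starting value of $a$ thus changes $b$ by an amount that is bounded in $r$.

The difference $x=a-b$ is a random walk confined between walls at $0$ and $\Gamma$. For reflected Brownian motion, the analogous exponential moments are given by a boundary eigenvalue problem [16]. We adapt that idea to a walk with finite steps and, for $Z_2$, with soft walls.

Fix an admissible $\lambda$ and write $s_\pm=\bar s\pm d$, with $\bar s$ real and $d$ nonnegative or imaginary. Let $f$ solve
$$
f''+2\bar sf'+s_-s_+f=0,\qquad f(x_1)>0,\qquad f'(x_1)=0 .
$$
Then $u=-f'/f$ obeys $u'=p(u)$. It runs monotonically from $0$ to $q$ as $x$ runs from $x_1$ to $x_2=x_1+\ell(\lambda)$, which is the origin of (7). Put
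$$
\Phi(a,b)=e^{-qb}f(a-b),\qquad H=-{\rm sgn}(q)\,\Phi .
$$
By (4), for all real $a$ and $b$,
$$
[H(a+X,b)]_{\rm av}=e^{-\lambda}H(a,b).\tag{17}
$$
On $[x_1,x_2]$ we have $\Phi>0$, $\partial_aH=|u|\Phi\ge0$ and $\partial_bH=|q-u|\Phi\ge0$.

We also need explicit expressions. The product $p(u)f^2e^{2\bar sx}$ is constant, and we normalize it to ${\rm sgn}(q)$. Set
$$
y_1=x-x_1,\qquad y_2=x_2-x,\qquad \mu_1=|p(0)|^{1/2},\qquad \mu_2=|p(q)|^{1/2},
$$
$$
E=e^{-qb-\bar sx},\qquad R(y)=\sinh(dy)/d .
$$
Solving the equation for $f$ from either end gives, for all $x$,
$$
\Phi=\frac E{\mu_1}\bigl(\cosh dy_1+\bar sR(y_1)\bigr)=\frac E{\mu_2}\bigl(\cosh dy_2+(q-\bar s)R(y_2)\bigr),\tag{18}
$$
$$
\partial_aH=\mu_1E\,R(y_1),\qquad \partial_bH=\mu_2E\,R(y_2).\tag{19}
$$
If $d$ is imaginary, (7) implies $|d|\le\pi/\ell$. In all cases, therefore,
$$
R(y)\le y/2\qquad\text{for}\quad -\ell/2\le y\le0 .\tag{20}
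$$

**Lemma 2.** *Fix $d_1<1$ and let $\lambda$ be admissible.*

*(i) If $\ell(\lambda)\ge\ln N+C$, then $\xi_q^{-1}\ge\lambda/q$.*

*(ii) If ${\rm Re}\,d\le d_1$ and $C\le\ell(\lambda)\le\ln N-C$, then $\xi_q^{-1}\le\lambda/q$.*

*Proof of (i).* Run the recursion for $Z_\infty(\Gamma)$ from $(0,0)$, with $\Gamma$ as on the left side of Lemma 1. Then $x$ stays in $[-D,\Gamma+D]$. Take $x_1=-D$. If $\ell\ge\Gamma+2D$, this range lies inside $[x_1,x_2]$, so the first two moves can only increase $H$.

By (17), the mean of $H$ after $r$ rounds is at least $e^{-\lambda r}$ times its initial value. On this range $\Phi$ is comparable to $e^{-qb}$, with factors independent of $r$. For either sign of $q$ we obtain
$$
q^{-1}\ln[Z_\infty^{-q}]_{\rm av}\le-r\lambda/q+O(1)\qquad(r\to\infty).
$$
Since $g_r\le1/Z_\infty$, the claim follows.

*Proof of (ii).* Take a large constant $w$, to be fixed below. Put $x_1=w$ and $\Gamma=\ell+2w$, and assume $\ell\ge2(w+D+1)$. Since $Z_2$ decreases in $\Gamma$, the hypothesis and Lemma 1 give $g_r\ge1/Z_2(\Gamma)$.

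Run the recursion for $Z_2(\Gamma)$ from $x=x_1$. The first two moves replace $e^{2x}$ by $e^{2x}+1$ and then $e^{-2x}$ by $e^{-2x}+e^{-2\Gamma}$. Hence $x$ stays in $[-D-1,\Gamma+D+1]$, and $w+y_j\ge-D-1$ for $j=1,2$. These moves raise $a$ by $t_1$ and $b$ by $t_2$, where
$$
t_j\le D+1,\qquad c\,e^{-2(w+y_j)}\le t_j\le C\,e^{-2(w+y_j)} .\tag{21}
$$
Here the $y_j$ are taken at the start of the round. Until $w$ is fixed, the constants do not depend on it.

The soft walls act at all distances, and we compensate for this with
$$
\psi_j=\mu_jE\,e^{-y_j},\qquad \psi=\psi_1+\psi_2 .
$$
The $\psi_j$ are proportional to $e^{-(\bar s\pm1)x}$. For real roots, $\bar s\pm1$ lie at least $1-d_1$ outside $[s_-,s_+]$. For complex roots they lie at least $\frac12$ from $s_*$, and $\phi(s_*)>-\lambda$. In both cases convexity provides a constant $\rho>0$ with
$$
[\psi(a+X,b)]_{\rm av}\ge e^{-\lambda}(1+\rho)\,\psi(a,b).\tag{22}
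$$
Denote values after the first two moves by a prime. We claim that, for large $w$,
$$
H'-H\le e^{-w}\bigl((1+\rho)\psi'-\psi\bigr).\tag{23}
$$

Since $q$ and $\bar s$ are bounded, the right side of (23) is at least
$$
e^{-w}\bigl(\rho-C(t_1+t_2)\bigr)\psi .\tag{24}
$$
By (19), the left side is $I_1+I_2$, where $I_j$ is the integral of $\mu_jE\,R(y_j)$ along the $j$-th move. Along these moves $E$ changes by a bounded factor and $y_j$ by a bounded amount. We have $|R(y)|\le Ce^y$ for $y\ge0$, and (20) covers the negative values that occur. With (21) this gives
$$
I_j\le Ce^{-2w}\psi_j .\tag{25}
$$

Choose $x_0$, independently of $w$, so that the bracket in (24) is at least $\rho/2$ whenever both $w+y_j\ge x_0$. In that region (23) follows from (25) once $w$ is large.

Suppose instead that $w+y_j<x_0$ for one index $j$. For large $w$ we then have $y_j\le-w/2$ throughout the round. Equations (20) and (21) give
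$$
I_j\le-c\,w\,t_j\,\mu_jE\le-c\,w\,e^{-w}\psi_j .
$$
Evaluating (18) at $x_1$ and at $x_2$ shows that $\mu_1/\mu_2$ and $\mu_2/\mu_1$ are at most $Ce^{\ell}$. Since $y_1+y_2=\ell$ and $y_j\le0$, it follows that $\psi\le C\psi_j$. The left side of (23) is thus at most $(C-cw)e^{-w}\psi_j$, while the right side is at least $-Ce^{-w}\psi_j$. This proves (23) for large $w$.

Put $W=H-e^{-w}\psi$. By (17), (22) and (23), the mean of $W$ after $r$ rounds is at most $e^{-\lambda r}$ times its initial value.

For $q>0$, the function $-W=\Phi+e^{-w}\psi$ is positive initially and is bounded above by a multiple of $e^{-qb}$. Hence $[Z_2^{-q}]_{\rm av}$ is at least a multiple of $e^{-\lambda r}$, which proves (ii).

For $q<0$ we have $s_-<q<0<s_+$. Both expressions in (18) are then positive combinations of $e^{\pm dy_j}$. The coefficient of $e^{-dy_j}$ in the bracket is $A_j/2d$, where $A_1=-s_-$ and $A_2=s_+-q$. Since $\mu_j^2\le2dA_j$,
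$$
e^{-w}\psi_j/\Phi\le4d^2e^{-dw}e^{-(1-d)(w+y_j)}\le C/w^2 .
$$
For large $w$ this gives $W\ge\Phi/2>0$. Hence $[Z_2^{-q}]_{\rm av}$ is at most a multiple of $e^{-\lambda r}$, which again proves (ii). ∎

*Proof of Theorem 1.* Take $d_1=(1+d_0)/2$ and move $\lambda$ away from $\lambda_\infty$ in the admissible direction. We first check that $\ell$ falls below a constant while ${\rm Re}\,d\le d_1$ still holds.

For $q>0$, ${\rm Re}\,d$ does not increase, and $\ell\le\pi/|d|\le C$ at the end of the admissible range. For $q<0$, suppose $d$ has grown to $d_1$. Since $\phi''\ge c$, $\lambda$ has moved by at least a constant. Since $|\phi'|\le D$, both roots have then moved at least a constant away from $[q,0]$, so $\ell\le C$.

Let $\lambda_1$ be the first point at which $\ell$ equals a sufficiently large constant. Apply Lemma 2(i) close to $\lambda_\infty$ and Lemma 2(ii) at $\lambda_1$. For $N\ge C$ this places $q/\xi_q$ between $\lambda_\infty$ (excluded) and $\lambda_1$.

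If $\ell(q/\xi_q)>\ln N+C$, part (i) at a slightly more distant $\lambda$ gives a contradiction. If $\ell(q/\xi_q)<\ln N-C$, part (ii) at a slightly nearer $\lambda$ gives one. ∎

*Proof of Theorem 2.* We evaluate $\ell$ near $\lambda_\infty$, which is the only place where it is large. In case (a), equation (5) gives
$$
\ell=\frac1k\Bigl(\arctan\frac{q-\bar s}k+\arctan\frac{\bar s}k\Bigr)=\frac\pi{\gamma k}+O(1).\tag{26}
$$
For distinct real roots,
$$
\ell=\frac1{s_+-s_-}\,\ln\frac{1-q/s_+}{1-q/s_-}.\tag{27}
$$
In case (b) the extremum in (6) is attained at exactly one endpoint $u_0\in\{0,q\}$, and $\phi'(u_0)\ne0$. One root lies at a distance of order $|\lambda-\lambda_\infty|$ from $u_0$, so
$$
\ell=-\Delta^{-1}\ln|\lambda-\lambda_\infty|+O(1).
$$
In case (c) this happens at both endpoints, and the coefficient doubles. Theorem 1 now gives all statements with $\Delta<2$. Lemma 2(i) gives $\xi_q^{-1}\ge\lambda_\infty/q$ and the lower bound in (10) for every $\Delta$.

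For the remaining upper bounds we compare with $Z_\infty$ directly. Fix a small $\eta>0$. The matrix $e^{-\eta(j-i)}\mathbf 1_{i\le j}$ has norm at most $(1-e^{-\eta})^{-1}$. Its minors are nonnegative and have the same support as those of $B^{-1}$. Comparing minors entry by entry, we get
$$
\|{\wedge^k}B^{-1}\|\le C_\eta^k\,\max\,\exp\sum_{n=1}^k\bigl(V_{j_n}-V_{i_n}+\eta(j_n-i_n)\bigr).
$$
Also $\coth x\le\max(1,t/x)\coth(t-1)$ for $t\ge2$. With $t=N^\eta$, equation (14) yields
$$
1/g_r\le Z_\infty^{\eta}(\Gamma)\,\coth^r(N^\eta-1),\qquad \Gamma=(1-\eta)\ln N-C'_\eta .\tag{28}
$$
The superscript $\eta$ refers to the walk with steps $X+\eta$.

For that walk, choose $\lambda$ with $\ell(\lambda)=\Gamma$ and take $x_1=0$. The first two moves act only while $x\in[-D,0]$ and $x\in[\Gamma,\Gamma+D]$, respectively, with $D$ increased by $\eta$. By (19) and (20) they cannot increase $H$. The end of the proof of Lemma 2(ii) then applies with $W=H$ and gives
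$$
\xi_q^{-1}\le\lambda/q+\ln\coth(N^\eta-1).
$$
Letting $N\to\infty$ and then $\eta\to0$ proves $q/\xi_q\to\lambda_\infty$ in all cases. In case (b) with $u_0=0$, the extremum stays at $0$ for small $\eta$. Then $|\lambda|=O(N^{-(1-\eta)\Delta_\eta})$ with $\Delta_\eta\to\Delta$, which proves (10).

The case $u_0=q$ follows by duality. Delete the first column and last row of $B$ and transpose the result. This gives an upper bidiagonal matrix $B'$ whose inverse has the form (15) with $-V$ in place of $V$, up to bounded factors. Define $g'_r$ from its singular values as in (14).

The function $\ln(\omega\coth N\varepsilon)$ has bounded variation in $\omega$ on bounded intervals. Interlacing of singular values therefore gives
$$
\ln(g'_r/g_r)=\ln(\det B'/\det B)+O(1)=V_r+O(1)\qquad(r\to\infty).
$$
Reweight each pair of couplings by $e^{-qX-\phi(q)}$. Then $[g_r^q]_{\rm av}$ is comparable to $e^{r\phi(q)}$ times the new average of $g_r'^{\,q}$. The new steps $-X$ have the cumulant function $\phi(q-s)-\phi(q)$. Its extremum is at $0$ and it has the same $\Delta$, so the previous case applies. ∎

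We can now read off the hierarchy, beginning with $N\to\infty$. For $q>0$ and $T\le T_c$ the lengths become infinite. Above $T_c$ they tend to $-q/\phi(\min(q,s_*))$, so all moments with $q\ge s_*$ decay at the same rate. Since $s_*=\delta+O(\delta^2)$,
$$
\xi_q\simeq\frac{2q}{\sigma^2\delta^2}\quad(q>0),\qquad \xi_0=\frac1{\sigma^2\delta}\qquad(T\downarrow T_c).\tag{29}
$$
The value of $\xi_0$ follows from $q\to0^\pm$ by monotonicity. Thus $\nu_q=2$ for every $q>0$, and not only for $q\to\infty$.

For $q<0$ the limit is $\xi_q^{-1}=\max\{0,\phi(q)\}/|q|$. Here $\phi(q)$ has a positive derivative in $T$, is positive at $T_c$, and is negative at low $T$. Each negative moment therefore has its own critical temperature $T_q<T_c$, defined by $\phi(q)=0$, with $\nu_q=1$.

The typical length at finite $N$ follows from the uniformity of Theorem 1 in $q$. Let $\alpha$ be the second zero of $\phi$, with $\alpha=0$ at $T_c$. For $T\neq T_c$ and $q\downarrow0$, the roots behave as $q/(v\xi_0)$ and $\alpha$. Equation (27) then gives, uniformly for $|\alpha|\le2d_0$,
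$$
\xi_0^{-1}=\frac{v}{1-e^{-\alpha(\ln N+O(1))}} .\tag{30}
$$
At $T_c$ one has $s_-s_+\simeq2q/(\sigma^2\xi_0)$ and $\bar s=O(q)$ instead. Together with (9), this yields
$$
\xi_0=\frac2{\sigma^2}\bigl(\ln N+O(1)\bigr),\qquad \xi_q=\frac{8q}{\pi^2\sigma^2}\bigl(\ln N+O(1)\bigr)^2\quad(q>0).\tag{31}
$$
Hence $z_q=\infty$ for all $q\ge0$ and any amount of disorder. The sizes used in [7] have $\ln N\le2.1$, so the finite $z_q$ fitted there are effective exponents.

A continuous hierarchy of exponents does appear in the corrections (10). For $0<q<s_*$, for instance, $\Delta=q'-q$, where $q'>s_*$ solves $\phi(q')=\phi(q)$. This exponent decreases from the Griffiths value $\alpha$ to zero as $q$ approaches $s_*$, where the logarithmic law (9) takes over.

The two laws in (31) are joined by moments of order $1/\ln N$. Let $N\to\infty$ with $q\ln N\to\tilde q\neq0$ and $\delta\ln N\to\tilde\delta$. Then
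$$
\frac q{\xi_q}\sim\frac{\sigma^2\,\tilde\lambda(\tilde q,\tilde\delta)}{2\ln^2N},\qquad \int_0^{\tilde q}\frac{du}{u^2-2\tilde\delta u+\tilde\lambda}=1,\tag{32}
$$
where the integrand is required to have the sign of $\tilde q$.

To see this, insert $\lambda=\sigma^2\tilde\lambda/(2\ln^2N)$ into (4) and use $\phi(s)=\sigma^2(s^2/2-\delta s)+O(s^3)$. Then $\ell(\lambda)/\ln N$ tends to the integral in (32). That integral decreases strictly from $\infty$ to $0$ as $\tilde\lambda/\tilde q$ increases, and Lemma 2 gives the claim. In closed form, the universal function $\tilde\lambda$ is the lowest branch of
$$
\tilde\lambda=\tilde\delta^2+\kappa^2=\tilde q\,(\tilde\delta+\kappa\cot\kappa),\qquad \kappa^2\in\mathbb R .\tag{33}
$$

This function also governs the probability distribution of the correlations. Set $\tilde\lambda(0,\tilde\delta)=0$. Then $\tilde q=u(1)$, where $u'=u^2-2\tilde\delta u+\tilde\lambda$ and $u(0)=0$. Since $\partial u(1)/\partial\tilde\lambda>0$, the function $\tilde\lambda$ is finite and smooth for all real $\tilde q$.

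For $r\ge N^2$ the error in (12) is negligible on the scale $r/\ln^2N$. The Gärtner–Ellis theorem [17] states that a finite, differentiable limiting cumulant function implies a large-deviation principle whose rate is its Legendre transform. In the same limit as (32), the variable
$$
\zeta=-\frac{2\ln N}{\sigma^2r}\,\ln G(r)
$$
therefore obeys a large-deviation principle with speed $\sigma^2r/(2\ln^2N)$ and universal rate
$$
I(\zeta)=\sup_{\tilde q}\,\bigl\{\tilde\lambda(\tilde q,\tilde\delta)-\tilde q\zeta\bigr\}.\tag{34}
$$

Finally we turn to the magnetization per site $m$ on an $L\times N$ torus at $T_c$. Take $q=1$ in the proof of Lemma 2(i), with $\ell=2(\Gamma+2D)$. By (5) and (26), $k\ell\to\pi/2$ and $\lambda\ge c/\ln^2N$. By (18), $f$ varies by at most a factor $2$ on the range of the walk when $N$ is large. Hence $[g_r]_{\rm av}\le2e^{-cr/\ln^2N}$.

Freezing two columns of the torus bounds their correlation by $(g+g')/(1+gg')\le g+g'$, where $g$ and $g'$ belong to the two arcs between them. Summing over distances gives
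$$
[\langle|m|\rangle]_{\rm av}^2\le[\langle m^2\rangle]_{\rm av}\le C\,\frac{\ln^2L_\tau}{L}.\tag{35}
$$
For $L_\tau\propto L^z$ the magnetization thus decays at least as fast as $L^{-1/2}\ln L$. The conventional scaling form with $\beta/\nu\approx0.17$ fitted in [7] cannot hold asymptotically for any finite $z$.

In conclusion, the generalized correlation lengths throughout the critical region follow from the single relation (8), in which the disorder enters only through $\phi$. All positive moments share $T_c$ and the exponent $\nu=2$. The dependence on $q$ appears in the amplitudes, in the critical temperatures of the negative moments, in the correction exponents $\Delta$, and in the universal function (33).

We have not determined the bounded term in (8). For $\Delta\ge2$ we have obtained the exponent in (10) but not the prefactor, and in the exceptional case (c) only the limit. Our lengths are defined with $r\to\infty$ first, so the power-law decay at $L_\tau=\infty$ and the exponent $\beta$ lie outside this analysis.

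## References

[1] B. M. McCoy and T. T. Wu, Phys. Rev. **176**, 631 (1968).

[2] R. Shankar and G. Murthy, Phys. Rev. B **36**, 536 (1987).

[3] D. S. Fisher, Phys. Rev. Lett. **69**, 534 (1992); Phys. Rev. B **51**, 6411 (1995).

[4] A. P. Young and H. Rieger, Phys. Rev. B **53**, 8486 (1996); A. P. Young, Phys. Rev. B **56**, 11691 (1997).

[5] D. S. Fisher and A. P. Young, Phys. Rev. B **58**, 9131 (1998).

[6] F. Iglói and H. Rieger, Phys. Rev. B **57**, 11404 (1998).

[7] A. Crisanti and H. Rieger, J. Stat. Phys. **77**, 1087 (1994).

[8] B. Derrida and H. J. Hilhorst, J. Phys. C **14**, L544 (1981); A. Crisanti, S. Nicolis, G. Paladin and A. Vulpiani, J. Phys. A **23**, 3083 (1990).

[9] B. Derrida and H. J. Hilhorst, J. Phys. A **16**, 2641 (1983).

[10] G. Genovese, G. Giacomin and R. L. Greenblatt, Commun. Math. Phys. **351**, 923 (2017); B. Havret, arXiv:1804.06166.

[11] G. Giacomin and R. L. Greenblatt, ALEA **19**, 701 (2022); J. De Moor, C. Sadel and H. Schulz-Baldes, arXiv:2411.11063; O. Collin, G. Giacomin, R. L. Greenblatt and Y. Hu, arXiv:2501.08797; O. Collin, arXiv:2511.18912.

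[12] K. Ramola and C. Texier, arXiv:1402.6943; C. Texier, arXiv:1907.08512.

[13] G. Grimmett, *The Random-Cluster Model* (Springer, Berlin, 2006), Chaps. 1 and 3.

[14] R. Łochowski, arXiv:0912.4533.

[15] T. D. Schultz, D. C. Mattis and E. H. Lieb, Rev. Mod. Phys. **36**, 856 (1964).

[16] M. Forde, R. Kumar and H. Zhang, arXiv:1409.1972; J. du Buisson and H. Touchette, arXiv:2005.01284.

[17] A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed. (Springer, New York, 1998), Theorem 2.3.6.
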